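\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hk}{\mathcal H^k}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Regularity for curvature flows with mobility]{Brakke's regularity theorem\\ for curvature flows with a general mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Brakke's local and partial regularity theorems, in every dimension and codimension, for varifolds whose velocity is a positive definite mobility tensor applied to the mean curvature, plus a subcritical forcing. The tensor need not be symmetric, so the motion of vortex filaments and membranes with friction is included. We use no parabolic monotonicity formula, no comparison principle and no bound on density ratios. For moving cycles the estimate holds up to the final time. An explicit translating network shows that, in contrast with mean curvature flow, this is false for general varifolds.
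\end{abstract}
\maketitle

\section{Introduction}
A family of $k$-dimensional surfaces in $\R^n$ moves by curvature with mobility $M$ if its normal velocity $v$ and its mean curvature vector $h$ satisfy
\begin{equation}\label{law}
v=M(x,t,\xi)h+u .
\end{equation}
Here $\xi$ is the oriented tangent plane, $M$ is positive definite on the normal space, and $u$ is a forcing term. The case $M=I$, $u=0$ is the mean curvature flow (MCF). For hypersurfaces $M$ is a scalar. In higher codimension it is a matrix, and there is no reason for it to be symmetric. The basic example is
\begin{equation}\label{skew}
v=a\,h+b\,Jh,\qquad a>0,\quad b\in\R,
\end{equation}
in codimension two, where $J$ is the rotation by $\pi/2$ in the normal plane. This is the local law of motion of vortex lines in a superfluid with friction \cite{Schwarz} and of scroll wave filaments \cite{Keener}. It interpolates between MCF and the binormal, or skew mean curvature, flow \cite{JS,SS}.

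For MCF, Brakke \cite{Brakke} introduced varifold solutions and a regularity theory with two main assertions. A flow which is weakly close to a plane of multiplicity one is a regular graph, and a flow of unit density is regular almost everywhere at almost every time. Kasai and Tonegawa \cite{KT} and Tonegawa \cite{Ton} gave complete proofs which allow a forcing term. Regularity up to the final time was proved by White \cite{White} for smooth flows, and for weak flows by Lahiri \cite{Lahiri}, Stuvard--Tonegawa \cite{ST} and De Philippis--Gasparetto--Schulze \cite{DGS}.

All these proofs use Huisken's monotonicity formula \cite{Huisken} or comparison with spheres, and both tools are lost for \eqref{law}. Under \eqref{skew} with $b\ne0$, for example, a round circle leaves its convex hull at once. Nor can $(M-I)h$ be regarded as a forcing term, since it is only square integrable. Weak flows of hypersurfaces with a scalar mobility are considered in \cite{ADMS}. We know of no regularity theorem for weak solutions of \eqref{law} with a matrix mobility, even for \eqref{skew} with $b/a$ small.

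The purpose of this paper is to extend both assertions to every mobility which is bounded, uniformly positive definite, uniformly continuous in $(x,\xi)$ and measurable in $t$ (Theorems \ref{main} and \ref{partial}). We also determine what happens at the final time. If the surfaces are cycles carried along by $v$, as vortices are, the estimate holds up to that time. This gives a local curvature estimate for smooth solutions of \eqref{skew}. For general varifolds, end-time regularity is false in codimension at least two, already for a smooth symmetric mobility (Theorem \ref{counter}). In the example a small loop travels along a straight line at high speed and consumes it.

The starting point of the proof is Brakke's `popping soap film' argument \cite[6.6]{Brakke}, in the form given in \cite[Section 5]{KT}. It bounds the $L^2$ norm of $h$ by the $L^2$ height, and it needs from the law of motion only that $v\cdot h$ be comparable to $|h|^2$ and $|v|^2$. From this one estimate we obtain what is usually supplied by the monotonicity formula. The defect in Brakke's inequality is of second order in the height, so test functions of either sign can be used and no $L^\infty$ height bound is needed. The Sobolev inequality prevents the height from concentrating on the non-graphical part. Lipschitz approximation at each fixed time then suffices for a blow-up, whose limit solves a linear system $\partial_tf=N(t)\Delta f$.

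Sections 2 and 3 contain notation, assumptions and results. Section 4 treats a single varifold and Section 5 proves the energy estimates. The local theorem is proved in Section 6 and partial regularity in Section 7. Section 8 deals with smoothness and with the counterexample.

\section{Preliminaries}
\subsection{Notation}
Let $1\le k<n$. We write $B_r(x)$ for the open ball in $\R^n$, $B_r=B_r(0)$, and $\omega_k$ for the volume of the unit ball of $\R^k$. A plane $T$ in the Grassmannian $\mathbf G(n,k)$ is identified with the orthogonal projection onto it. We put $B^T_r=B_r\cap T$, and when $T$ is fixed we write
\[
z=Tx,\qquad y=T^\perp x .
\]
Linear maps carry the Hilbert--Schmidt norm $|\cdot|$ and the operator norm $\|\cdot\|$. The set of unit simple $k$-vectors is $\mathbf G^o(n,k)$. If $\xi$ and $\xi_T$ orient $S$ and $T$, then $|\xi\cdot\xi_T|$ is the Jacobian of the projection $S\to T$. In terms of principal angles one checks that
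\begin{equation}\label{angles}
T^\perp\cdot S=\tfrac12|S-T|^2,\qquad 0\le1-|\xi\cdot\xi_T|\le\tfrac12|S-T|^2 .
\end{equation}
For $0<\varsigma<1$ and a function $f(z,t)$ we set
\[
[f]_{1+\varsigma}=\sup\frac{|\nabla f(z,t)-\nabla f(z',t')|}{\max\{|z-z'|,|t-t'|^{1/2}\}^\varsigma}+\sup\frac{|f(z,t)-f(z,t')|}{|t-t'|^{(1+\varsigma)/2}} .
\]

\subsection{Integral varifolds}
We identify an integral $k$-varifold in an open set $U$ with its weight $\mu$, and denote its approximate tangent plane by $S$. It has generalized mean curvature $h$ if
\begin{equation}\label{fv}
\int\dv_SX\,d\mu=-\int h\cdot X\,d\mu\qquad\text{for }X\in C^1_c(U;\R^n).
\end{equation}
In that case $h\perp S$ almost everywhere \cite[Chapter 5]{Brakke}. For $0<s<r$ and $B_r(x)\Subset U$ one has \cite[\S17]{Simon}
\begin{equation}\label{mono}
s^{-k}\mu(B_s(x))\le r^{-k}\mu(B_r(x))+\int_s^r\rho^{-k}\int_{B_\rho(x)}|h|\,d\mu\,d\rho .
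\end{equation}
The Sobolev inequality \cite[Section 7]{Allard}, \cite{MS} bounds the $L^{k/(k-1)}(\mu)$ norm ($L^\infty$ if $k=1$) of $0\le\phi\in C^1_c(U)$ by $C\int(|S\nabla\phi|+|h|\phi)\,d\mu$. Hence, for every Borel set $A$,
\begin{equation}\label{sob}
\int_A\phi\,d\mu\le C\mu(A)^{1/k}\int(|S\nabla\phi|+|h|\phi)\,d\mu .
\end{equation}
We also use Allard's compactness theorem \cite[6.4]{Allard}: a sequence of integral varifolds with locally bounded mass and first variation subconverges to an integral varifold.

\section{Assumptions and main results}
\subsection{Assumptions}
Fix $0<\lambda\le1$, a non-decreasing function $\sigma\geq0$ with $\sigma(0+)=0$, and exponents $2\le p,q<\infty$ with
\[
\varsigma:=1-\frac kp-\frac2q>0 .
\]
Let $U\subset\R^n$ be open and $I$ an interval. A \emph{flow} in $U\times I$ consists of a Borel family $\{\mu_t\}_{t\in I}$ of Radon measures on $U$ and Borel maps $h,v:U\times I\to\R^n$, $\xi:U\times I\to\mathbf G^o(n,k)$. We consider the following conditions.

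\smallskip\noindent
\textbf{(A1)} For a.e.\ $t$, $\mu_t$ is an integral $k$-varifold with generalized mean curvature $h(\cdot,t)$, its tangent planes $S$ are oriented by $\xi(\cdot,t)$, and $v\perp S$. The measures $\mu_t$ are locally uniformly bounded, and $h,v\in L^2_{\rm loc}(d\mu_t\,dt)$.

\smallskip\noindent
\textbf{(A2)} For all $t_1<t_2$ in $I$ and $0\le\phi\in C^1_c(U\times[t_1,t_2])$,
\begin{equation}\label{brakke}
\mu_{t}(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+(\nabla\phi-\phi h)\cdot v\big)\,d\mu_t\,dt .
\end{equation}

\smallskip\noindent
\textbf{(A3)} $M:I\times\mathbf G^o(n,k)\to{\rm Hom}(\R^n,\R^n)$ is Borel, $\|M\|\le\lambda^{-1}$, and
\[
M(t,\xi)w\cdot w\ge\lambda|w|^2\ \text{ for }w\perp\xi,\qquad\|M(t,\xi)-M(t,\xi')\|\le\sigma(|\xi-\xi'|).
\]
Either $M$ is even in $\xi$, or the current $\xi\mu_t$ has no boundary in $U$ for a.e.\ $t$.

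\smallskip\noindent
\textbf{(A4)} Almost everywhere $|v-M(t,\xi)h|\le\delta|h|+g$, where $0\le\delta\le\lambda/2$, $g\ge0$, and
\[
\|g\|:=\Big(\int_I\Big(\int_Ug^p\,d\mu_t\Big)^{q/p}dt\Big)^{1/q}<\infty .
\]

The next condition is needed only for estimates up to the final time.

\smallskip\noindent
\textbf{(A5)} There are $k$-currents $Z_t$ without boundary in $U$ such that $\|Z_t\|\le\mu_t$ for all $t$, $Z_t=\xi\mu_t$ for a.e.\ $t$, and
\[
|Z_{t_2}(\Phi)-Z_{t_1}(\Phi)|\le\int_{t_1}^{t_2}\!\!\int|v||d\Phi|\,d\mu_t\,dt
\]
for all $t_1<t_2$ and all smooth $k$-forms $\Phi$ with compact support in $U$.

\subsection{Comments on the assumptions}
Condition (A2) is Brakke's way of saying that $v$ is the normal velocity. A smooth family of properly embedded oriented surfaces satisfies it with equality, and satisfies (A5) by Cartan's formula. The law \eqref{skew} corresponds to $M=aI+bJS^\perp$. This is not even in $\xi$, and the second alternative in (A3) then prevents the orientation from flipping within a sheet. The term $\delta|h|$ in (A4) allows us to freeze the dependence of a mobility on $x$.

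The class of forcing terms is that of \cite{KT}. The dilation $(x,t)\mapsto(x/R,t/R^2)$ preserves all the assumptions and replaces $\|g\|$ by $R^\varsigma\|g\|$. We assume no bound on the ratios $r^{-k}\mu_t(B_r(x))$, because the usual source of such a bound is Huisken's formula. The existence of weak solutions is not discussed in this paper.

\subsection{Main results}
The interior case $\tau=1$ and the end-time case $\tau=0$ are treated together. Set
\[
I_R=[-R^2,\tau R^2],\qquad s_1=1,\qquad s_0=-\tfrac12 .
\]

\begin{thm}\label{main}
Given $0<\nu<1$, there are $\varepsilon>0$ and $C<\infty$, depending only on $n,k,\lambda,\sigma,p,q,\nu$, for which the following holds. Let $\tau\in\{0,1\}$ and $T\in\mathbf G(n,k)$. Suppose that a flow in $B_R\times I_R$ satisfies {\rm(A1)--(A4)} with $\delta\le\varepsilon$, and also {\rm(A5)} if $\tau=0$. Assume
\begin{equation}\label{mass}
\mu_{-R^2}(B_R)\le(2-\nu)\omega_kR^k,\qquad\mu_{s_\tau R^2}(B_{R/2})\ge\nu\omega_k(R/2)^k,
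\end{equation}
\[
E:=\Big(R^{-k-4}\int_{I_R}\int_{B_R}|T^\perp x|^2\,d\mu_t\,dt\Big)^{1/2}+R^\varsigma\|g\|\le\varepsilon .
\]
Then there is $f:B^T_{R/2}\times I_{R/2}\to T^\perp$ such that $\mu_t=\Hk\lfloor_{{\rm graph}\,f(\cdot,t)}$ in $B_{R/2}$ for every $t\in I_{R/2}$, and
\[
R^{-1}\sup|f|+\sup|\nabla f|+R^\varsigma[f]_{1+\varsigma}\le CE .
\]
\end{thm}

For a smooth solution of \eqref{skew}, the case $\tau=0$ and Schauder estimates bound the second fundamental form in $B_{R/4}$ at the final time by $CE/R$.

\begin{define}
A point $x\in\spt\mu_t$ is regular if, in a space-time neighborhood of $(x,t)$, each $\mu_s$ is $\Hk$ restricted to the graph of $f(\cdot,s)$ over a fixed plane, where $[f]_{1+\varsigma}<\infty$.
\end{define}

\begin{thm}\label{partial}
Let $I$ be open and let a flow satisfy {\rm(A1)}, {\rm(A2)} and \eqref{law}, with $\|\,|u|\,\|<\infty$. Suppose that $M(x,\cdot,\cdot)$ satisfies {\rm(A3)} for each $x$, and that $\|M(x,t,\xi)-M(x',t,\xi)\|\le\sigma(|x-x'|)$.
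\begin{enumerate}
\item If $\mu_t$ has unit density for a.e.\ $t$, then for a.e.\ $t$ the points of $\spt\mu_t$ which are not regular form a relatively closed set of $\Hk$ measure zero.
\item Suppose that $M$ is smooth, that $u=S^\perp u_0$ for a smooth field $u_0(x,t)$, and that $M$ is even in $\xi$ or {\rm(A5)} holds. Then near every regular point the flow is a smooth solution of \eqref{law}.
\end{enumerate}
\end{thm}

\begin{thm}\label{counter}
Let $n-k\ge2$. There is a smooth, even, symmetric and positive definite mobility $M(\xi)$, equal to the identity for planes near $T$, for which the case $\tau=0$ of Theorem \ref{main} is false without {\rm(A5)}. The counterexamples have unit density and uniformly bounded density ratios, and satisfy $v=Mh$ with equality in \eqref{brakke}.
\end{thm}

Below, $C$ denotes constants depending only on $n,k,\lambda,\sigma,p,q,\nu$ and on the test functions in use.

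\section{Lipschitz approximation at a fixed time}
By a \emph{cutoff} we mean a smooth radial function $\psi\ge0$, non-increasing in $|x|$, equal to $1$ on $B_{9/10}$ and compactly supported in $B_1$. We fix $T$ and a cutoff with
\[
\bc:=\int_T\psi^4\,d\Hk>(1-\nu/2)\,\omega_k .
\]
In this section $\mu$ is an integral varifold in $B_1$ with $h\in L^2_{\rm loc}(\mu)$. Define
\[
\alpha^2=\int\psi^4|h|^2\,d\mu,\qquad e^2=\int_{B_1}|y|^2\,d\mu,\qquad\beta=\alpha+e,
\]
\[
d(\mu)=\sup\{|\mu(B)-\Hk(T\cap B)|:\ B\subset B_{7/8}\text{ an open ball}\}.
\]
Spheres are null sets for $\Hk\lfloor_T$. Therefore $d(\mu_j)\to0$ whenever $\mu_j\to\Hk\lfloor_T$ in $B_{9/10}$. We begin with the usual tilt estimate, cf.\ \cite[8.13]{Allard}.

\begin{lemma}\label{tilt}
For every cutoff, $\int\psi^2(|S-T|^2+|S^\perp x|^2)\,d\mu\le C(\alpha e+e^2)$.
\end{lemma}
\begin{proof}
Take $X=\psi^2y$ in \eqref{fv}. By \eqref{angles} and $|Sy|\le|S-T||y|$,
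\[
\tfrac12\int\psi^2|S-T|^2\,d\mu\le\alpha e+2\int\psi|\nabla\psi||S-T||y|\,d\mu .
\]
Apply Young's inequality, and then use $|S^\perp x|\le|y|+|S-T|$ in $B_1$.
\end{proof}

In the next proposition it is essential that $\alpha$ enters with a power larger than $2$, as it does in \cite[5.4]{Brakke} and \cite[Section 4]{KT}. We use a smaller power than those works. In return, the upper density bound at good points follows from \eqref{mono}.

\begin{prop}\label{lip}
There is $\varepsilon_1>0$ such that the following holds when $d(\mu)\le\varepsilon_1$ and $\beta\le\varepsilon_1$. There are $f:T\to T^\perp$ with ${\rm Lip}\,f\le\sqrt n$ and a compact set $G\subset\overline{B_{3/4}}\cap{\rm graph}\,f$ such that $\mu\lfloor_G=\Hk\lfloor_G$ and
\begin{gather}
\mu(B_{3/4}\setminus G)+\Hk(B^T_{5/8}\setminus T(G))\le C(\alpha^{2+2/k}+\alpha e+e^2),\label{bad}\\
\|f\|_{W^{1,2}(B^T_{5/8})}\le C\beta,\label{w12}\\
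\int_{B_{5/8}\setminus G}|y|^2\,d\mu+\int_{B^T_{5/8}\setminus T(G)}|f|^2\,d\Hk\le C\beta^{2+2/k}.\label{nonconc}
\end{gather}
\end{prop}
\begin{proof}
Let $0<\kappa\le\min\{1/64,\omega_k/4\}$. We choose $\kappa$ in Step 1, depending only on $n,k$, and then take $\varepsilon_1$ small. Let $G$ be the set of $x\in\overline{B_{3/4}}$ such that, for all $0<r\le1/8$,
\begin{gather}
\int_{B_r(x)}|h|\,d\mu\le\kappa r^{k-1/2},\qquad\int_{B_r(x)}|S-T|^2\,d\mu\le\kappa r^k,\label{g1}\\
|T^\perp x|\le\kappa,\qquad\mu(\overline{B_r(x)})\ge\tfrac12\omega_kr^k.\label{g2}
\end{gather}
These conditions are closed, so $G$ is compact. For small $\varepsilon_1$ we have $\mu(B_{1/8}(x))\le\frac54\omega_k8^{-k}$ on $\overline{B_{3/4}}$. By \eqref{mono}, if \eqref{g1} holds for $s<r\le1/8$, then
\begin{equation}\label{upper}
\mu(B_r(x))\le\tfrac32\omega_kr^k\qquad\text{for }s\le r\le1/8 .
\end{equation}
In particular the density lies between $1/2$ and $3/2$ on $G$, and $\mu\lfloor_G=\Hk\lfloor_G$.

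\emph{Step 1: the graph.} If $\kappa$ is small, then for $x\in G$ and $0<r\le4\kappa$:
\begin{enumerate}
\item[(a)] no $x'\in G$ satisfies $|x'-x|=r$ and $|T^\perp(x'-x)|\ge r/2$;
\item[(b)] $\mu(B_{r/2}(x+rw))\ge\omega_k(r/4)^k$ for every unit vector $w\in T$.
\end{enumerate}
Otherwise take counterexamples with $\kappa\to0$, move $x$ to the origin and dilate by $1/r$. By \eqref{g1} and \eqref{upper}, a subsequence converges to a stationary integral varifold in $\R^n$ with $S=T$ a.e.\ and with mass at most $\frac32\omega_k\rho^k$ in each $B_\rho$. Stationarity makes it invariant under translations along $T$, so it is a sum of planes parallel to $T$ with integer multiplicities. By the mass bound and \eqref{g2} it is $\Hk\lfloor_T$. This is incompatible with the failure of (b). By \eqref{g2} at $x'$, it is also incompatible with the failure of (a).

If $x,x'\in G$ and $|T^\perp(x-x')|\ge|x-x'|/2$, then $|x-x'|\le4\kappa$, and so $x=x'$ by (a). Hence $G$ is the graph of a $1$-Lipschitz function on $T(G)$. Step 3 will show that $G\ne\emptyset$. In orthonormal coordinates on $T^\perp$ we extend the function by
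\begin{equation}\label{ext}
f^l(z)=\min_{x\in G}\big((T^\perp x)^l+|z-Tx|\big).
\end{equation}

\emph{Step 2: the mass outside $G$.} At a point of density at least $1$, \eqref{g1} and \eqref{mono} imply the mass bound in \eqref{g2}. Also $\mu(\{|y|>\kappa\})\le\kappa^{-2}e^2$. It remains to consider the points $x\in B_{3/4}$ where \eqref{g1} fails for some $r$. Let $s=s(x)$ be the supremum of such $r$. Then \eqref{upper} holds, and one of the inequalities \eqref{g1} holds with the reverse sign $\ge$ at $r=s$. If it is the first, the Cauchy--Schwarz inequality gives $s^k\le Cs\int_{B_s(x)}|h|^2\,d\mu$, and in particular $s\le C\alpha^{2/k}$. So in both cases
\[
s^k\le C\int_{B_s(x)}\big(\alpha^{2/k}|h|^2+|S-T|^2\big)\,d\mu .
\]
For small $\varepsilon_1$ this forces $5s\le1/8$, so that $\mu(B_{5s}(x))\le Cs^k$. Vitali's covering lemma and Lemma \ref{tilt} now bound the first term of \eqref{bad}.

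\emph{Step 3: the holes.} For $z\in B^T_{5/8}$ we have $\mu(B_\kappa(z))\ge\omega_k\kappa^k-\varepsilon_1>\mu(B_{3/4}\setminus G)$. Thus $r:=\dist(z,T(G))<\kappa$. Suppose $r>0$, and take $x\in G$ with $|Tx-z|=r$. The ball $B_{r/2}(z+T^\perp x)$ lies in $B_{3/4}\setminus G$ and projects into $B_{r/2}(z)$. By (b) its mass is at least $\omega_k(r/4)^k$. Vitali's lemma in $T$ gives $\Hk(B^T_{5/8}\setminus T(G))\le C\mu(B_{3/4}\setminus G)$, which completes \eqref{bad}.

\emph{Step 4: the height.} The right side of \eqref{bad} is at most $C\beta^2$, and $|\nabla f|\le C|S-T|$ a.e.\ on $T(G)$. Hence $\|\nabla f\|_{L^2(B^T_{5/8})}\le C\beta$. The set $T(G)$ covers half of $B^T_{5/8}$ and $\int_{T(G)}|f|^2\le e^2$, so Poincar\'e's inequality gives \eqref{w12}.

Apply \eqref{sob} with $A=B_{5/8}\setminus G$ and $\phi=\eta|y|^2$, where $0\le\eta\in C^1_c(B_{3/4})$ equals $1$ on $B_{5/8}$. The integral on the right is at most $C\int_{B_{3/4}}(|y|^2+|y||S-T|+|h||y|^2)\,d\mu\le C\beta^2$. This bounds the first term of \eqref{nonconc}. The second is bounded in the same way, by the Euclidean Sobolev inequality for $|f|^2\in W^{1,1}(B^T_{5/8})$.
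\end{proof}

\begin{prop}\label{massprop}
Under the hypotheses of Proposition \ref{lip},
\begin{equation}\label{loj}
|\mu(\psi^4)-\bc|\le C\big(\alpha^{2+2/k}+\alpha^{3/2}e^{1/2}+e^2\big).
\end{equation}
If $\xi$ orients $\mu$ and $\xi\mu$ has no boundary in $B_1$, then for one of the two orientations $\xi_T$ of $T$,
\begin{equation}\label{orient}
\Big|\int\psi^4\,\xi\cdot\xi_T\,d\mu-\bc\Big|+\int\psi^4|\xi-\xi_T|^2\,d\mu\le C\beta^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $\chi(x)=2^k\psi^4(2x)$, so that $\int_T\chi=\bc$ and $\chi(x)=\chi(z)+O(|y|^2)$. The area formula on $G$, \eqref{angles} and \eqref{bad} give
\[
|\mu(\chi)-\bc|\le C(\alpha^{2+2/k}+\alpha e+e^2).
\]
Regard $\psi$ and $\chi$ as functions of the radius, and put $a(r)=r^{-k}\int_0^r(\psi^4-\chi)s^{k-1}ds$. Then $a$ is constant near $0$, and $a(r)=-r^{-k}\int_r^1\psi^4s^{k-1}ds$ for $r\ge1/2$. Since $\psi$ is non-increasing, $|a|+|a'|/r\le C\psi^4$. We have
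\[
\dv_S\big(a(|x|)x\big)=\psi^4-\chi-a'|S^\perp x|^2/|x| .
\]
By \eqref{fv}, the perpendicularity of $h$ and Lemma \ref{tilt},
\[
|\mu(\psi^4-\chi)|\le C\int\psi^4\big(|S^\perp x|^2+|h||S^\perp x|\big)d\mu\le C(\alpha^{3/2}e^{1/2}+\alpha e+e^2).
\]
As $\alpha e\le\alpha^{3/2}e^{1/2}+e^2$, this proves \eqref{loj}.

For \eqref{orient}, fix $r_*<1$ with $\spt\psi\subset B_{r_*}$. Take $\zeta\in C^\infty_c(T^\perp)$, equal to $1$ near $0$, with $\spt\zeta\subset B_{(1-r_*)/2}$. Define a signed measure on $B^T_{r_*}$ by
\[
\varrho(\phi)=\int\phi(z)\zeta(y)\,\xi\cdot\xi_T\,d\mu .
\]
Let $dz$ be the volume form of $T$ and $Y\in C_c^\infty(B^T_{r_*};T)$. The current $\xi\mu$ vanishes on $d(\zeta\,\iota_Ydz)=\zeta\dv Y\,dz+d\zeta\wedge\iota_Ydz$. Hence $|\varrho(\dv Y)|\le Ce^2\sup|Y|$. Thus $\varrho$ is a BV function, and $\|\varrho-\bar\varrho\|_{L^1}\le Ce^2$ for a constant $\bar\varrho$.

By the area formula and \eqref{bad}, on $B^T_{1/2}$ the function $\varrho$ is within $C\beta^2$ in $L^1$ of a function with values $\pm1$. So $|\bar\varrho-1|\le C\beta^2$ for one choice of $\xi_T$. Since $\psi^4(x)=\psi^4(z)\zeta(y)+O(|y|^2)$, the first term of \eqref{orient} is at most $C\beta^2$. The second is then bounded by \eqref{loj} and $|\xi-\xi_T|^2=2-2\,\xi\cdot\xi_T$.
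\end{proof}

\section{Energy estimates}
\subsection{Curvature in terms of height}
For a flow, $\alpha$, $e$ and $\beta$ are functions of $t$. Put $\gamma(t)^2=\int\psi^4g^2\,d\mu_t$. By (A3) and (A4),
\begin{equation}\label{coer}
h\cdot v\ge\tfrac\lambda2|h|^2-g|h|,\qquad|v|\le\tfrac2\lambda|h|+g .
\end{equation}
Since $v$ is normal, $|\nabla\psi^4\cdot v|\le C\psi^3|S^\perp x||v|$, and Lemma \ref{tilt} gives
\begin{equation}\label{flux}
\int|\nabla\psi^4\cdot v|\,d\mu_t\le C(\alpha+\gamma)(\alpha e+e^2)^{1/2}.
\end{equation}
From \eqref{brakke} and Young's inequality we obtain, for every cutoff,
\begin{equation}\label{energy}
\mu_{t_2}(\psi^4)-\mu_{t_1}(\psi^4)+\frac\lambda4\int_{t_1}^{t_2}\alpha^2\,dt\le C_1\int_{t_1}^{t_2}(e^2+\gamma^2)\,dt .
\end{equation}

\begin{define}
A flow in $B_1\times I_1$ is $E$-flat with respect to $T$ if it satisfies {\rm(A1)--(A4)}, {\rm(A5)} in case $\tau=0$, and \eqref{mass} with $R=1$, and if
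\[
\int_{I_1}e^2\,dt\le E^2,\qquad\|g\|\le E .
\]
\end{define}

Let $I_*=[-\frac34,\frac34\tau]$. When we deal with sequences of flows we usually omit the index $j$.

\begin{prop}\label{pop}
Consider $E_j$-flat flows with $0<E_j\to0$. Then
\begin{equation}\label{close}
\sup_{t\in I_*}d(\mu_t)\to0 .
\end{equation}
For all large $j$, all $t_1<t_2$ in $I_*$ and all $\phi\in C^1_c(B_{9/10})$, of either sign,
\begin{gather}
\int_{I_*}\Big(\beta^2+\int\psi^4|v|^2\,d\mu_t\Big)dt+\sup_{t\in I_*}\int_{B_{3/4}}|y|^2\,d\mu_t\le CE^2,\label{cacc}\\
\Big|\mu_{t_2}(\phi)-\mu_{t_1}(\phi)-\int_{t_1}^{t_2}\!\!\int\nabla\phi\cdot v\,d\mu_t\,dt\Big|\le CE^2\sup|\phi| .\label{almost}
\end{gather}
\end{prop}

Step 3 below is the argument of \cite[6.6]{Brakke} and \cite[Section 5]{KT}. That it needs only a short time when the height is small was observed in \cite{ST}. Comparing the mass with a form, as in Step 4, is a standard device, used for the binormal flow in \cite{JS}.

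\begin{proof}
\emph{Step 1: local bounds.} H\"older's inequality gives $\int_{I_1}\gamma^2\le CE^2(1+\sup_t\mu_t(\psi^4))$. Use this in \eqref{energy} with $t_1=-1$, and absorb the supremum. For every cutoff and large $j$ we find
\[
\sup_{I_1}\mu_t(\psi^4)+\int_{I_1}\alpha^2\,dt\le C,\qquad\int_{I_1}\gamma^2\,dt\le CE^2 .
\]

\emph{Step 2: the multiplicity.} Let $I'=[-\frac78,s_\tau-\frac18]$. We claim that $\mu_{t_j}\to\Hk\lfloor_T$ in $B_1$ for every choice of $t_j\in I'$. It suffices to prove this along a subsequence.

By Step 1 and Chebyshev's inequality there are times $t_j^-\in(-1,-\frac78)$ and $t_j^+\in(s_\tau-\frac18,s_\tau)$ at which the varifolds are integral, $e\to0$, and $\int_K|h|^2\,d\mu$ is bounded in $j$ for each $K\Subset B_1$. Along a subsequence, $\mu_{t_j^\pm}$ converge to integral varifolds supported in $T$ with mean curvature in $L^2_{\rm loc}$. This mean curvature is normal to $T$, so \eqref{fv} with tangential fields shows that the multiplicities are constant integers $Q^\pm\geq0$. By \eqref{energy} and \eqref{mass},
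\[
\nu\omega_k2^{-k}\le Q^+\bc\le Q^-\bc\le(2-\nu)\omega_k<2\bc .
\]
Thus $Q^\pm=1$. Now \eqref{energy}, for arbitrary cutoffs, and \eqref{coer} show that the integral of $|h|^2+|v|^2$ over $K\times[t_j^-,t_j^+]$ tends to $0$. The claim follows from \eqref{brakke} on $[t_j^-,t_j]$ and on $[t_j,t_j^+]$.

\emph{Step 3: the mass is $\bc+O(E^2)$.} Set
\[
m(t)=\mu_t(\psi^4)-\bc,\qquad F(t)=m(t)-C_1\int_{-1}^t(e^2+\gamma^2)\,ds .
\]
Then $|F-m|\le CE^2$, and
\begin{equation}\label{Fdec}
F(t_2)-F(t_1)\le-\frac\lambda4\int_{t_1}^{t_2}\alpha^2\,dt .
\end{equation}
By Step 2, $a_j:=\sup_{I'}|F|\to0$ and $\sup_{I'}d(\mu_t)\to0$. The set $\{e>8E\}$ has measure at most $1/64$. For almost every other $t\in I'$,
\[
|m|\le C(\alpha^{2+2/k}+\alpha^{3/2}E^{1/2}+E^2).
\]
Indeed this is \eqref{loj} if $\alpha\le\varepsilon_1/2$, and otherwise it follows from $|m|\le1$. If in addition $|F(t)|\ge KE^2$ for a large constant $K$, we deduce
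\[
\alpha^{-2}\le C\big(|F|^{-k/(k+1)}+E^{2/3}|F|^{-4/3}\big).
\]
Let $a\ge KE^2$. By \eqref{Fdec}, the set $\{a\le|F|<2a\}$ consists of at most two intervals, on each of which $\int\alpha^2\le4a/\lambda$. Its intersection with $I'\cap\{e\le8E\}$ therefore has measure at most $C(a^{1/(k+1)}+(E^2/a)^{1/3})$. Sum over $a=2^iKE^2\le a_j$, $i\ge0$. For a suitable fixed $K$ and large $j$ we get
\[
\big|\{t\in I':|F|\ge KE^2\}\big|\le\tfrac1{64}+C\big(a_j^{1/(k+1)}+K^{-1/3}\big)<\tfrac1{16}.
\]
Since $F$ is monotone, $|F|<KE^2$ on $I''=[-\frac{13}{16},s_\tau-\frac3{16}]$. By \eqref{Fdec},
\begin{equation}\label{msmall}
\sup_{I''}|m|+\int_{I''}\alpha^2\,dt\le CE^2 .
\end{equation}
If $\tau=1$, then $I''\supset I_*$.

\emph{Step 4: the case $\tau=0$.} By \eqref{msmall} there is $t_1\in[-\frac{13}{16},-\frac34]$ with $\beta(t_1)\le CE$ and $Z_{t_1}=\xi\mu_{t_1}$, at which Proposition \ref{massprop} applies. Orient $T$ as in \eqref{orient} and put $\Phi=\psi^4dz$. Then $Z_{t_1}(\Phi)\ge\bc-CE^2$ and $|d\Phi|=|T^\perp\nabla\psi^4|\le C\psi^3|y|$. For $t_1\le t\le0$, (A5) yields
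\[
m(t)\ge Z_t(\Phi)-\bc\ge-CE^2-C\int_{t_1}^te\,(\alpha+\gamma)\,ds\ge-CE^2-\frac\lambda8\int_{t_1}^t\alpha^2\,ds .
\]
On the other hand $m(t)+\frac\lambda4\int_{t_1}^t\alpha^2\le CE^2$ by \eqref{energy}. So \eqref{msmall} holds with $I_*$ in place of $I''$ in this case too.

\emph{Step 5: the defect.} The integral bound in \eqref{cacc} now follows from \eqref{coer}. For $t_1<t_2$ in $I_*$ define
\begin{equation}\label{defect}
D(\phi)=\int_{t_1}^{t_2}\!\!\int(\nabla\phi-\phi h)\cdot v\,d\mu_t\,dt-\mu_{t_2}(\phi)+\mu_{t_1}(\phi).
\end{equation}
This functional is linear, and $D(\phi)\ge0$ for $\phi\ge0$. By \eqref{flux} and the bounds just proved, $D(\psi^4)\le CE^2$. For $\phi\in C^1_c(B_{9/10})$ both functions $(\sup|\phi|)\psi^4\pm\phi$ are non-negative, so $|D(\phi)|\le CE^2\sup|\phi|$. The integral of $\phi\,h\cdot v$ obeys the same bound, and \eqref{almost} follows.

Take $\phi=\eta|y|^2$ in \eqref{almost}, with $\eta\ge0$ equal to $1$ on $B_{3/4}$. Since $|\nabla\phi|\le C|y|$, the oscillation of $\mu_t(\phi)$ on $I_*$ is at most $CE^2$. So is its mean, and \eqref{cacc} is proved. Finally, \eqref{almost} extends the convergence of Step 2, in $B_{9/10}$, from the time $-3/4$ to all of $I_*$. This gives \eqref{close}.
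\end{proof}

\subsection{Clearing out}
The following is a version of \cite[6.3]{Brakke}.

\begin{lemma}\label{clear}
There is $\eta_0>0$ such that the following holds. If a flow in $B_1\times[-1,0]$ satisfies {\rm(A1)--(A4)}, $\sup_t\mu_t(B_1)\le\eta_0$ and $\|g\|\le\eta_0$, then $\mu_0(B_{1/2})=0$.
\end{lemma}
\begin{proof}
Fix $x\in B_{1/2}$ and $s\in[-\frac12,0]$. For $r\le1/2$ let
\[
a(r)=\sup_{s-r^2\le t\le s}r^{-k}\mu_t(B_r(x)).
\]
We claim that $a(r)\le1$ implies
\begin{equation}\label{rec}
a(r/2)\le C\big(a(r)^{1+1/k}+r^{2\varsigma}\|g\|^2\big).
\end{equation}
To prove this, rescale so that $r=1$, $x=0$, $s=0$, and write $a=a(1)$. For $\phi=\chi^2$, \eqref{coer} bounds the integrand of \eqref{brakke} by
\[
-\tfrac\lambda4\chi^2|h|^2+C\big(|\nabla\chi|^2+|\chi\partial_t\chi|+\chi^2g^2\big).
\]
Choosing $\chi$ independent of $t$ gives $\int_{-1}^0\int_{B_{7/8}}|h|^2\le C(a+\|g\|^2)$. By \eqref{sob},
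\[
\int_{-1}^0\mu_t(B_{3/4})\,dt\le Ca^{1/k}\int_{-1}^0\int_{B_{7/8}}(1+|h|)\,d\mu_t\,dt\le Ca^{1/k}(a+\|g\|^2).
\]
Now choose $\chi$ supported in $B_{3/4}\times(-1,0]$ and equal to $1$ on $B_{1/2}\times[-\frac14,0]$. This gives \eqref{rec}.

For small $\eta_0$, iteration of \eqref{rec} shows $a(r)\to0$ as $r\to0$. Thus $\mu_s$ has density zero everywhere in $B_{1/2}$. By (A1), $\mu_s(B_{1/2})=0$ for a.e.\ $s\in[-\frac12,0]$, and \eqref{brakke} gives the same for $s=0$.
\end{proof}

\begin{cor}\label{near}
For each $0<\eta\le1/8$ there is $\varepsilon_2(\eta)>0$ such that every $\varepsilon_2(\eta)$-flat flow satisfies
\begin{enumerate}
\item $d(\mu_t)\le\eta$ for $t\in I_*$;
\item $\spt\mu_t\cap B_{3/4}\subset\{|y|\le\eta\}$ for $-\frac12\le t\le\frac\tau2$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) restates \eqref{close}. If $x\in B_{3/4}$ and $|T^\perp x|>\eta$, then $B_\eta(x)$ lies in $B_{7/8}$ and misses $T$. By (1), with a smaller number in place of $\eta$, we may assume $\mu_s(B_\eta(x))\le\eta_0\eta^k$ on $I_*$. Lemma \ref{clear} then shows $x\notin\spt\mu_t$.
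\end{proof}

\section{H\"older estimate for the gradient}
\subsection{Decay of the height}
\begin{prop}\label{decay}
There are $0<\theta\le1/8$, $C_0<\infty$ and $0<\varepsilon_0<1$ such that the following holds. Suppose that a flow is $E$-flat, with $0<E\le\varepsilon_0$, $\delta\le\varepsilon_0$ and $\|g\|\le\varepsilon_0E$. Then there is an affine map $L:T\to T^\perp$ with $|L(0)|+|\nabla L|\le C_0E$ and
\[
\int_{I_\theta}\int_{B_{2\theta}}|y-L(z)|^2\,d\mu_t\,dt\le\theta^{k+4+2\varsigma}E^2 .
\]
\end{prop}
\begin{proof}
We first fix the constants. Let $N(t)$ be a measurable family of endomorphisms of $T^\perp$ with
\begin{equation}\label{Ncond}
\|N\|\le\lambda^{-1},\qquad Nw\cdot w\ge\lambda|w|^2 .
\end{equation}
Let $\Omega=B^T_{1/2}\times I_{1/2}$, and suppose that in the sense of distributions
\begin{equation}\label{linear}
\partial_tf=N(t)\Delta f\ \text{ in }\Omega,\qquad\|f\|_{L^2(\Omega)}\le1 .
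\end{equation}
Spatial mollifications of $f$ and their spatial derivatives solve the same system. The usual local energy estimate needs only \eqref{Ncond}. Applied repeatedly, it bounds all spatial derivatives of $f$, and hence $\partial_tf$, on $B^T_{1/4}\times I_{1/4}$. So $L_f(z)=f(0,0)+\nabla f(0,0)z$ satisfies
\begin{equation}\label{taylor}
|L_f(0)|+|\nabla L_f|\le C_0,\qquad\int_{I_\theta}\int_{B^T_{2\theta}}|f-L_f|^2\le C_0\theta^{k+6}
\end{equation}
for $\theta\le1/8$, with $C_0=C_0(n,k,\lambda)$. The area element of a $\sqrt n$-Lipschitz graph is at most $C_2=(1+n)^{k/2}$. Fix $\theta$ with $C_0C_2\theta^2<\theta^{2\varsigma}$.

If no $\varepsilon_0$ works, there are counterexamples with $E_j\to0$, $\delta_j\to0$ and $\|g_j\|/E_j\to0$. After rotations they all have the same $T$. Proposition \ref{pop} applies to them.

\emph{Step 1: the blow-up sequence.} Call $t\in I_{1/2}$ \emph{good} if the conditions required for a.e.\ time hold at $t$ and $\beta(t)\le E^{1/2}$. By \eqref{cacc}, the remaining times have measure at most $CE$. At a good time Proposition \ref{lip} gives a set $G_t$ and a function, which we write as $Ef_j(\cdot,t)$. At other times put $f_j=0$. The function $f_j$ is measurable, because \eqref{g1} and \eqref{g2} need only be imposed for rational $r$ and the extension \eqref{ext} is explicit. We have
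\begin{equation}\label{negl}
\int_{\rm good}\beta^{2+2/k}\,dt+\int_{\rm not\ good}\int_{B_{3/4}}|y|^2\,d\mu_t\,dt\le C(E^{2+1/k}+E^3)=o(E^2).
\end{equation}
By \eqref{w12} and \eqref{nonconc}, the sequence $f_j$ is bounded in $L^2(I_{1/2};W^{1,2}(B^T_{1/2}))$, and $\limsup\|f_j\|_{L^2(\Omega)}\le1$.

For $\phi\in C^\infty_c(B_{1/2})$ define
\[
P_j^\phi(t)=E^{-1}\int\phi\,y\,d\mu_t\in T^\perp .
\]
These functions are uniformly bounded, by \eqref{cacc}. At a good time, the area formula, \eqref{angles} and \eqref{bad} give $|P_j^\phi-\int_T\phi f_j|\le C\beta^2/E$. Since $\int_{\rm good}\beta^4\le CE^3$, it follows that
\begin{equation}\label{moment}
P_j^\phi-\int_T\phi f_j\,d\Hk\to0\qquad\text{in }L^2(I_{1/2}).
\end{equation}

\emph{Step 2: the equation for the moments.} There is a measurable choice of orientations $\xi_j(t)$ of $T$ such that
\begin{equation}\label{freeze}
\int_{I_{1/2}}\int_{B_{1/2}}\|M_j(t,\xi)-M_j(t,\xi_j(t))\|^2\,d\mu_t\,dt\to0 .
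\end{equation}
Indeed, at good times $\int_{B_{1/2}}|\xi-\xi_T|^2\,d\mu_t\le C\beta^2$ for the better of the two orientations $\xi_T$. For cycles this is \eqref{orient}. For even $M_j$ it follows from \eqref{angles} after changing the sign of $\xi$ where necessary. Now use that $\min\{\sigma(r),2/\lambda\}^2\le\eta+C_\eta r^2$ for every $\eta>0$.

Let $N_j(t)$ be the restriction of $T^\perp M_j(t,\xi_j(t))$ to $T^\perp$. It satisfies \eqref{Ncond}. Since $|Th|\le|S-T||h|$, (A4) gives
\[
|T^\perp v-N_jT^\perp h|\le C\big(\delta_j+\|M_j(t,\xi)-M_j(t,\xi_j)\|+|S-T|\big)|h|+g .
\]
By \eqref{cacc} and \eqref{freeze}, the integral of the right side over $B_{1/2}\times I_{1/2}$ is $o(E)$. Apply \eqref{almost} to the components of $\phi\,y$. The term $y\,(\nabla\phi\cdot v)$ contributes $O(E^2)$, and so
\[
P_j^\phi(t_2)-P_j^\phi(t_1)=\int_{t_1}^{t_2}N_j(t)\,E^{-1}\!\int\phi\,T^\perp h\,d\mu_t\,dt+o(1),
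\]
uniformly in $t_1,t_2\in I_{1/2}$.

Let $w\in T^\perp$ be a unit vector. Use \eqref{fv} first with $X=\phi w$, noting that $|T^\perp Sw|\le|S-T|^2$, and then with $X=(w\cdot y)T\nabla\phi$. With $\Delta_T$ the Laplacian in $z$, this gives
\[
\int\phi\,w\cdot h\,d\mu_t=-\int T\nabla\phi\cdot Sw\,d\mu_t+O(\beta^2)=\int(w\cdot y)\Delta_T\phi\,d\mu_t+O(\beta^2).
\]
Consequently, uniformly in $t_1,t_2$,
\begin{equation}\label{momeq}
P_j^\phi(t_2)-P_j^\phi(t_1)=\int_{t_1}^{t_2}N_j(t)P_j^{\Delta_T\phi}(t)\,dt+o(1).
\end{equation}

\emph{Step 3: strong convergence.} By \eqref{momeq}, $P_j^\phi$ is within $o(1)$ of a bounded equi-Lipschitz sequence. By \eqref{moment}, the functions $t\mapsto\int_T\phi f_j$ are therefore precompact in $L^2(I_{1/2})$ for each $\phi$. Rellich's theorem gives, for every $\eta>0$, finitely many $\phi_i\in C_c^\infty(B^T_{1/2})$ such that
\[
\|w\|_{L^2}^2\le\eta\|w\|_{W^{1,2}}^2+\sum_i\Big|\int_T\phi_iw\Big|^2\qquad\text{for all }w\in W^{1,2}(B^T_{1/2}).
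\]
Applying this to differences $f_j-f_{j'}$, we see that a subsequence of $f_j$ converges in $L^2(\Omega)$ to some $f$. We may also assume $N_j\rightharpoonup N$ weakly$^*$ in $L^\infty$. The conditions \eqref{Ncond} are convex, so $N$ satisfies them. By \eqref{moment} and \eqref{momeq}, $f$ satisfies \eqref{linear}.

\emph{Step 4: conclusion.} Split the integral of $|y-EL_f(z)|^2$ over $B_{2\theta}\times I_\theta$ into the part over the sets $G_t$ and the rest. The rest is $o(E^2)$, by \eqref{bad}, \eqref{nonconc} and \eqref{negl}. Hence
\begin{align*}
\limsup_{j\to\infty}E^{-2}\int_{I_\theta}\int_{B_{2\theta}}|y-EL_f(z)|^2\,d\mu_t\,dt
&\le C_2\int_{I_\theta}\int_{B^T_{2\theta}}|f-L_f|^2\\
&<\theta^{k+4+2\varsigma}
\end{align*}
by \eqref{taylor}. So $L=E_jL_f$ has the required properties for large $j$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume $R=1$. We may also assume $E>0$, since the proof applies with any small positive upper bound in place of $E$. Fix $\eta>0$ with
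\[
\eta\le\theta/20,\qquad2\eta\le(1-\nu)\omega_k(\theta/32)^k .
\]
Put
\[
E_0=(8^{(k+4)/2}+\varepsilon_0^{-1})E,\qquad E_i=\theta^{i\varsigma}E_0,\qquad r_i=\theta^i/8 .
\]
We take $\varepsilon$ so small that $E_0\le\min\{\varepsilon_0,\varepsilon_2(\eta),\theta/(20C_0)\}$ and $\delta\le\varepsilon_0$. It will be decreased finitely many more times.

\emph{Step 1: iteration.} Fix $(z_0,t_0)\in B^T_{1/2}\times I_{1/2}$. We construct affine maps $\ell_i:T\to T^\perp$, with graphs $A_i$ and base points $x_i=z_0+\ell_i(z_0)$, such that $\ell_0=0$,
\begin{equation}\label{incr}
|\ell_{i+1}(z_0)-\ell_i(z_0)|\le2C_0E_ir_i,\qquad|\nabla\ell_{i+1}-\nabla\ell_i|\le CE_i,
\end{equation}
and the following holds.
\begin{itemize}
\item[$(*)_i$] The flow, centered at $(x_i,t_0)$ and dilated by $1/r_i$, is $E_i$-flat with respect to $A_i-x_i$.
\end{itemize}
The forcing of this dilated flow has norm at most $r_i^\varsigma\|g\|\le\varepsilon_0E_i$. Note also that \eqref{incr} keeps $|\nabla\ell_i|\le CE_0\le1/2$.

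For $i=0$, the height bound follows from the choice of $E_0$, and \eqref{mass} follows from Corollary \ref{near}(1) for the original flow. Assume $(*)_i$. Proposition \ref{decay} gives an affine plane $A_{i+1}$ within distance $C_0E_ir_i$ of $x_i$ and at an angle at most $CE_i$ from $A_i$. This plane is the graph of a map $\ell_{i+1}$ satisfying \eqref{incr}. Since $B_{r_{i+1}}(x_{i+1})\subset B_{2\theta r_i}(x_i)$, the height bound in $(*)_{i+1}$ holds. For small $E_0$,
\[
\Hk\big(A_i\cap B_{r_{i+1}/2}(x_{i+1})\big)\ge\tfrac{1+\nu}2\,\omega_k(r_{i+1}/2)^k .
\]
Corollary \ref{near}(1) at step $i$ and the choice of $\eta$ then give both inequalities \eqref{mass} at step $i+1$. This completes the induction.

By \eqref{incr} the maps $\ell_i$ converge to an affine map $\ell$, and
\[
r_i^{-1}|\ell(z_0)-\ell_i(z_0)|+|\nabla\ell-\nabla\ell_i|\le CE_i .
\]
Define $f(z_0,t_0)=\ell(z_0)$ and $X=z_0+\ell(z_0)$. For $0<r\le1/16$ choose $i$ with $r_{i+1}<2r\le r_i$. Then $(*)_i$ and Corollary \ref{near}(1) give
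\begin{gather}
\int_{t_0-r^2}^{t_0}\int_{B_r(X)}|y-\ell(z)|^2\,d\mu_t\,dt\le CE^2r^{k+4+2\varsigma},\label{camp}\\
\mu_t\big(B_{r/8}(X+rw)\big)\ge\tfrac12\omega_k(r/16)^k\label{lower}
\end{gather}
for $w\in T$, $|w|\le1/2$ and $t_0-r^2\le t\le t_0$. For \eqref{lower} we used that $X+rw$ lies within $CE_0r_i\le r/16$ of $A_i$. Since $E_i\to0$, the same corollary applies with arbitrarily small $\eta$ for large $i$. Hence
\begin{equation}\label{dens}
\lim_{r\to0}\frac{\mu_{t_0}(B_r(X))}{\omega_kr^k}=1 .
\end{equation}

\emph{Step 2: the support.} Let $x\in\spt\mu_t\cap B_{3/4}$ with $t\le t_0$. We claim that
\begin{equation}\label{trap}
\max\{|Tx-z_0|,|t-t_0|^{1/2}\}\le r_i/4\quad\Longrightarrow\quad|x-x_i|<r_i/2 .
\end{equation}
For $i=0$ this follows from Corollary \ref{near}(2) for the original flow. Suppose that \eqref{trap} holds for $i$ and that its hypothesis holds for $i+1$. Corollary \ref{near}(2) at step $i$ gives $\dist(x,A_i)\le\eta r_i$. Therefore
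\[
|x-x_{i+1}|\le\tfrac98|Tx-z_0|+2\eta r_i+2C_0E_ir_i\le\big(\tfrac9{32}+\tfrac15\big)r_{i+1}<\tfrac12r_{i+1},
\]
and the claim follows. Taking $t=t_0$ and $Tx=z_0$ shows that $\spt\mu_{t_0}\cap B_{1/2}$ lies in the graph of $f(\cdot,t_0)$.

\emph{Step 3: the estimate.} Take a second point $(z',t')\in B^T_{1/2}\times I_{1/2}$ with $t'\le t_0$, and let $\ell'$ and $X'$ correspond to it. Put $\rho=\max\{|z'-z_0|,|t'-t_0|^{1/2}\}$, and suppose first that $\rho$ is below a small fixed constant. By \eqref{dens} and \eqref{trap}, $|X'-X|\le C\rho$. Applying \eqref{camp} at both points gives
\[
\int_{t'-\rho^2}^{t'}\int_{B_\rho(X')}|(\ell-\ell')(z)|^2\,d\mu_t\,dt\le CE^2\rho^{k+4+2\varsigma}.
\]
Let $w$ maximize $|(\ell-\ell')(z'+\rho w)|$ over $|w|\le1/2$, and call the maximum $H$. Then $\|\nabla(\ell-\ell')\|\le2H/\rho$, so $|(\ell-\ell')(z)|\ge3H/4$ on $B_{\rho/8}(X'+\rho w)$. By \eqref{lower}, $H\le CE\rho^{1+\varsigma}$. That is,
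\[
|f(z',t')-f(z_0,t_0)-\nabla\ell\,(z'-z_0)|\le CE\rho^{1+\varsigma},\qquad|\nabla\ell-\nabla\ell'|\le CE\rho^\varsigma .
\]
For larger $\rho$ these inequalities follow from $|f|+|\nabla\ell|\le CE$. Hence $\nabla f(z_0,t_0)=\nabla\ell$ and $[f]_{1+\varsigma}\le CE$. Finally, in $B_{1/2}$ the measure $\mu_{t_0}$ is carried by a $C^1$ graph and has density $1$ at each of its points. So it equals $\Hk$ restricted to that graph. \qed

\section{Partial regularity}
We prove Theorem \ref{partial}(1). As in \cite[6.12]{Brakke} and \cite[Section 9]{KT}, we work at a time when no mass is lost suddenly. On a small ball $B_r(x)$, (A4) holds with the mobility $M(x,\cdot,\cdot)$, with $\delta=\sigma(r)$ and with $g=|u|$.

By (A2), the distribution $\phi\mapsto\iint(\partial_t\phi+(\nabla\phi-\phi h)\cdot v)\,d\mu_t\,dt$ is non-negative. It is thus a Radon measure $\mathcal D$ on $U\times I$. For $0\le\phi\in C^1_c(U)$, the quantity \eqref{defect} is the increment of a non-decreasing function of time, whose distributional derivative is the projection of $\phi\mathcal D$ to $I$. Hence
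\begin{equation}\label{twoside}
0\le D(\phi)\le\int_{U\times[t_1,t_2]}\phi\,d\mathcal D .
\end{equation}
Let $\mathcal E=\mathcal D+(|h|^2+|v|^2)\,d\mu_t\,dt$. For all but countably many $t_0$ we have $\mathcal E(U\times\{t_0\})=0$. Fix such a $t_0$ at which $\mu_{t_0}$ is an integral varifold of unit density. Then for $\Hk$-a.e.\ $x\in U$,
\begin{equation}\label{zero}
\lim_{r\to0}r^{-k}\mathcal E\big(B_r(x)\times[t_0-r^2,t_0+r^2]\big)=0 .
\end{equation}
Indeed, let $K\Subset K'\Subset U$ and let $\rho$ be small. By Vitali's lemma, the points of $K$ where the upper limit exceeds $\eta$ are covered by balls of radii $5\rho_i\le5\rho$ with
\[
\eta\sum_i\rho_i^k\le\mathcal E(K'\times[t_0-\rho^2,t_0+\rho^2]).
\]
The right side tends to $0$ with $\rho$.

Let $\mu^r_t$ denote the flow centered at $(x,t_0)$ and dilated by $1/r$. For $\Hk$-a.e.\ $x\in U$, the measures $\mu_0^r$ converge as $r\to0$ to a limit $\mu^0$ which is either $0$ or $\Hk\lfloor_T$ for some plane $T$; see \cite[\S3 and \S11]{Simon}. Fix such an $x$ at which \eqref{zero} also holds. For $\phi\in C^1_c(B_2)$ and $|t|\le1$, \eqref{twoside} and the Cauchy--Schwarz inequality give
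\[
|\mu^r_t(\phi^2)-\mu^r_0(\phi^2)|\le o(1)\Big(1+\sup_{|s|\le1}\mu_s^r(\phi^2)^{1/2}\Big).
\]
It follows that the supremum stays bounded, and that $\mu_t^r\to\mu^0$ in $B_2$, uniformly for $|t|\le1$.

If $\mu^0=0$, Lemma \ref{clear} shows that $x\notin\spt\mu_{t_0}$. If $\mu^0=\Hk\lfloor_T$, the hypotheses of Theorem \ref{main} with $\tau=1$ hold for small $r$, and $x$ is regular. Regularity is an open condition, so the proof is complete. \qed

\section{Smoothness and the final time}
\subsection{$C^\infty$ regularity}
We prove Theorem \ref{partial}(2). For MCF, the passage from Brakke's inequality to the equation is treated in \cite{Ton,MTT}. The following short argument uses a H\"older exponent larger than $1/2$.

At a regular point, Theorem \ref{main} applies at small scales with $T$ the tangent plane. Since $u$ is locally bounded, $p$ and $q$ may be taken large. We may thus assume that $\varsigma>1/2$ and that $|\nabla f|$ is small. Under (A5), the constancy theorem and the continuity of $Z_t$ show that $\xi$ is a continuous orientation of the graphs. If $M$ is even we may assume the same.

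Let $g_{ij}$ be the induced metric and $W=\sqrt{\det g_{ij}}$. By \eqref{fv}, $\partial_i(Wg^{ij}\partial_jf)=WT^\perp h$. The area integrand is uniformly convex for small gradients, so difference quotients give $\nabla^2f\in L^2_{\rm loc}$ in space-time. Moreover $h=S^\perp(g^{ij}\partial_{ij}f)$.

Let $f_r$ and $W_r$ be mollifications by an even kernel, at scale $r$ in space and $r^2$ in time. Then
\[
|f-f_r|+r^2|\partial_tf_r|\le C_3r^{1+\varsigma},\qquad|W-W_r|+r|\nabla W_r|+r^2|\partial_tW_r|\le C_3r^\varsigma .
\]
Take a unit vector $w\in T^\perp$ and a smooth compactly supported $\eta(z,t)\ge0$. The function
\[
\phi=\eta\,W_r^{-1}\big(2C_3r^{1+\varsigma}+w\cdot(y-f_r)\big)
\]
is non-negative near the graph. After cutting it off away from the graph, we may use it in \eqref{brakke}. On the graph $\phi=O(r^{1+\varsigma})$, and we obtain
\[
0\le\iint\eta\,w\cdot\big(T^\perp v-\nabla f_r\,Tv-\partial_tf_r\big)\,dz\,dt+O(r^{2\varsigma-1}).
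\]
Let $r\to0$, and use both $w$ and $-w$. This shows $\partial_tf=(T^\perp-\nabla f\,T)v\in L^2_{\rm loc}$, that is,
\[
\partial_tf=(T^\perp-\nabla f\,T)\big(MS^\perp(g^{ij}\partial_{ij}f)+S^\perp u_0\big).
\]
Regard this as a linear system for $f$. Its coefficients are H\"older continuous, and it satisfies the Legendre--Hadamard condition since $|\nabla f|$ is small. By the interior $L^p$ and Schauder theory for such systems \cite{Schlag}, a solution with $\partial_tf,\nabla^2f\in L^2$ has H\"older continuous $\partial_tf$ and $\nabla^2f$. The coefficients are smooth functions of $(z,t,f,\nabla f)$, so repeated differentiation gives $f\in C^\infty$. \qed

\subsection{Failure of end-time regularity}
We prove Theorem \ref{counter}, first for curves in $\R^3=\mathbb C\times\R$. Let $\mathbf e=(0,1)$ and $T=\R\mathbf e$. Let $j_0\in(0,\pi)$ be the first zero of the Bessel function $J_0$, and put $\vartheta(s)=j_0\cos2\pi s$. Define
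\[
Y(s)=\Big(\int_{-1/2}^s\exp(i\vartheta(s'))\,ds',\ \tfrac{\sqrt3}2-\sqrt{1-s^2}\Big),\qquad|s|\le\tfrac12 .
\]
Since $\int_{-1/2}^{1/2}\exp(i\vartheta)=J_0(j_0)=0$, this is a loop based at the origin, and it lies in the lower half-space. It is simple. Indeed, $Y(s)=Y(s')$ forces $s'=\pm s$, and $\int_0^s\sin\vartheta>0$ for $0<s<1/2$. Its unit tangent $\mathbf t$ and curvature vector $h$ satisfy
\[
\mathbf t(s)=\big(\sqrt{1-s^2}\exp(i\vartheta(s)),\,s\big),\qquad h\cdot\mathbf e=\sqrt{1-s^2}>0 .
\]

Let $\Gamma$ be the union of the loop and the ray $\{s\mathbf e:s\ge0\}$. As $\vartheta$ is even,
\[
\mathbf t(-\tfrac12)-\mathbf t(\tfrac12)+\mathbf e=0 .
\]
So the triple junction at the origin is balanced, and $\mathcal H^1\lfloor_\Gamma$ has bounded generalized mean curvature. Put $\mu_t=\mathcal H^1\lfloor_{\Gamma+t\mathbf e}$ and $v=S^\perp\mathbf e$. By \eqref{fv} with $X=\phi\,\mathbf e$,
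\[
\int\nabla\phi\cdot\mathbf e\,d\mu_t=\int(\nabla\phi-\phi h)\cdot v\,d\mu_t .
\]
Hence \eqref{brakke} holds with equality.

We now construct the mobility. On the ray $v=h=0$. On the loop $v\cdot h=\mathbf e\cdot h>0$, and we set
\[
M=\frac{v\otimes v}{v\cdot h}+I-\frac{h\otimes h}{|h|^2}.
\]
This matrix is symmetric and positive definite, fixes $\mathbf t$, and maps $h$ to $v$. The equation $\mathbf t(s')=-\mathbf t(s)$ would force $s'=-s$, and is then impossible because $\vartheta$ is even. So $s\mapsto\R\mathbf t(s)$ is a smooth embedding of $[-\frac12,\frac12]$ into $\mathbf G(3,1)\setminus\{T\}$, and $M$ is a function of the tangent line. The positive definite symmetric maps of a normal plane form a convex set. A partition of unity therefore extends $M$ to a smooth symmetric positive definite mobility on $\mathbf G(3,1)$ which preserves normal planes and equals $I$ near $T$.

For $0<\rho<1/4$, the networks $\rho\Gamma+(t/\rho)\mathbf e$ solve $v=Mh$ with this same $M$. For $t\le-\rho$ they coincide with $T$ in $B_1$, so \eqref{mass} holds with $R=1$ and $\tau=0$. They lie within distance $\rho$ of $T$, so $E\le C\rho$. Yet for $-\rho/2<t\le0$ they have a triple junction in $B_{1/2}$. The conclusion of Theorem \ref{main} thus fails for arbitrarily small $E$.

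For general $k$ and $n\ge k+2$, take the product with $\R^{k-1}$, include it in $\R^n$, and extend $M$ to $\mathbf G(n,k)$ in the same way. \qed

\medskip
In this example the Gaussian density ratio centered at the junction tends to $1$ at large scales and to $3/2$ at small scales. For MCF this is ruled out by Huisken's formula. So that formula fails by a definite amount, even for flows arbitrarily close to a plane near which the mobility is the identity.

\end{document}
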